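\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\repname}{}
\newtheorem*{repinner}{\repname}
\newenvironment{rep}[2]{\renewcommand{\repname}{#1~\ref{#2}}\begin{repinner}}{\end{repinner}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ER}{\exists\RR}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\lin}{span}

\title[Universality theorems for triangulated surfaces]{Universality theorems for triangulated surfaces\\ and linear embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that deciding whether a triangulated closed orientable surface can be built in $\RR^3$ from flat triangles, without self-intersections, is complete for the existential theory of the reals. Up to homotopy, every open primary basic semi-algebraic set is a retract of the realization space of such a surface. Both statements also hold in $\RR^4$. In particular, some triangulated surfaces have no linear embedding in $\RR^4$.

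The surfaces come from a universality theorem for simplicial complexes that is valid in every dimension $d\ge3$. It shows that linear embeddability of $m$-dimensional complexes in $\RR^d$ is $\ER$-complete in the whole range $\max(3,m)\le d\le 2m$.
\end{abstract}

\maketitle

\section{Introduction}

Surfaces assembled from flat triangles are among the oldest objects of discrete geometry, and they are the usual way to store a shape in a computer. By Steinitz's theorem, every triangulated sphere occurs as such a surface in $\RR^3$. The corresponding question for the other closed orientable surfaces goes back to Gr\"unbaum \cite[Section~13.2]{Gru67}. No characterization of the realizable triangulations is known, and the complexity of recognizing them has remained open; see \cite[Section~2.2]{HLZ}.

We approach this problem through \emph{realization spaces}. For a simplicial complex $K$, let $\cR_d(K)$ be the space of its linear embeddings in $\RR^d$. For an order type $\chi$ of points in general position in $\RR^d$, let $\cR(\chi)$ be the space of configurations that have it. Both are taken up to affine maps. By Mn\"ev's theorem, $\cR(\chi)$ can be arbitrarily complicated. We show that the mere absence of self-intersections can impose any order type on a set of vertices.

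\subsection{Universality for simplicial complexes}
Call a complex \emph{sparse} if any two of its maximal faces share at most one vertex. Topologically, such a complex is a thickened graph. Its linear embeddings are nevertheless universal.

\begin{rep}{Theorem}{thm:complex}
Fix $d\ge3$. From an abstract order type $\chi$ in dimension $d$ one can compute in polynomial time a connected sparse complex $K$ of dimension $\lceil d/2\rceil$ such that $\cR(\chi)$ is a retract of $\cR_d(K)$. In particular, $K$ is realizable in $\RR^d$ if and only if $\chi$ is realizable.
\end{rep}

The dimension of $K$ cannot be lowered, since a generic placement embeds any complex of dimension less than $d/2$.

\subsection{Universality for triangulated surfaces}
A sparse $2$-complex does not branch along its edges, so it can be completed to a surface. This leads to the main result. Throughout, a \emph{surface} is a triangulated, closed, connected, orientable $2$-manifold.

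\begin{rep}{Theorem}{thm:surface}
Let $d\in\{3,4\}$. From an abstract order type $\chi$ in dimension $d$ one can compute in polynomial time a surface $\Sigma$ such that $\cR(\chi)$ is a retract of $\cR_d(\Sigma)$.
\end{rep}

\begin{rep}{Corollary}{cor:univ}
Let $d\in\{3,4\}$. Every open primary basic semi-algebraic set is homotopy equivalent to a retract of $\cR_d(\Sigma)$ for some surface $\Sigma$.
\end{rep}

The case of the empty set shows that Whitney's embedding theorem has no analogue for linear embeddings of a given triangulation.

\begin{rep}{Corollary}{cor:four}
There is a surface that has no linear embedding in $\RR^4$.
\end{rep}

\subsection{Complexity}
The reductions are deterministic. Since every surface is realizable in $\RR^5$, the next statement settles the complexity in every ambient dimension.

\begin{rep}{Corollary}{cor:hard}
Deciding whether a surface has a linear embedding in $\RR^3$ is $\ER$-complete, and in particular NP-hard. The same holds in $\RR^4$.
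\end{rep}

For general complexes we obtain all nontrivial cases above the plane.

\begin{rep}{Corollary}{cor:gem}
For all $m$ and $d$ with $\max(3,m)\le d\le 2m$, deciding whether an $m$-dimensional complex has a linear embedding in $\RR^d$ is $\ER$-complete, even for sparse complexes.
\end{rep}

\subsection{Context and related work}

\subsubsection{Polyhedral surfaces}
All triangulated tori are realizable in $\RR^3$ \cite{ABE}. The first non-realizable orientable surface, of genus $6$, was found by Bokowski and Guedes de Oliveira \cite{BG}, and Schewe \cite{Sch} gave examples in every genus $g\ge5$. Both proofs are computer searches through oriented matroids. Brehm \cite{Bre} had earlier excluded a triangulated M\"obius strip by linking numbers. Gr\"unbaum \cite{Gru70} conjectured that an $m$-complex that embeds topologically in $\RR^{2m}$ also embeds linearly. Brehm and Sarkaria \cite{BS} disproved this for general complexes. To our knowledge the case of surfaces, decided by Corollary~\ref{cor:four}, had remained open.

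\subsubsection{Universality}
The subject starts with Mn\"ev's theorem \cite{Mne,Sho} and with Richter-Gebert's theorem on $4$-polytopes \cite{RG}. Brehm announced a universality theorem for polyhedral surfaces in which non-triangular faces are allowed; see \cite{Zie}. There the flatness of the faces supplies equations, whereas a triangulation imposes only open conditions.

Our starting point is the work of Adiprasito, Padrol and Theran \cite{APT}. They prove universality up to retraction, and $\ER$-completeness, for Delaunay triangulations of unbounded dimension, and they ask for universality in dimension three. We obtain the same two conclusions in dimension three for triangulated surfaces. Their conjecture itself, which concerns the Delaunay condition, is not treated here.

The closest earlier result is due to Abrahamsen, Kleist and Miltzow \cite{AKM}. They prove $\ER$-completeness for $m$-complexes in $\RR^d$ when $d\ge3$ and $m\in\{d-1,d\}$, and leave the other cases of Corollary~\ref{cor:gem} open. Their complexes are not manifolds.

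\subsubsection{The method}
A sparse complex encloses nothing, so topology alone cannot hold its vertices in place. We use counting instead. Many copies of a configuration share few vertices, and each copy enforces just one non-crossing condition, chosen at random. There are too few order types to exploit the conditions that were left out.

The union bound over order types rests on \cite{GP}, and was applied to random complexes by Newman and Pavelka \cite{NP}. To embed all the copies at once we need superlinearly many polygons that meet only in vertices; for triangles this was achieved by K\'arolyi and Solymosi \cite{KS}. We also use the linear versions of the theorems of van Kampen \cite{vK} and Conway--Gordon \cite{CG}, with their known proof by Gale duality, and lexicographic extensions \cite{OM}.

\subsection{Open problem: universality in fixed genus}
The genus of our surfaces grows with the input. Is realizability in $\RR^3$ decidable in polynomial time for each fixed genus? We also do not know whether the retraction in Corollary~\ref{cor:univ} can be replaced by a homotopy equivalence.

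\subsection{Reading guide}
Section~\ref{sec:prelim} fixes notation and states the results we quote. Section~\ref{sec:complex} constructs one finite gadget and deduces Theorem~\ref{thm:complex} from it. Section~\ref{sec:surface} closes sparse complexes up to surfaces and proves the corollaries.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We fix $d\ge3$ and put $k=\lceil d/2\rceil$, so that $2\le k\le d-1$. For $p\in\RR^d$ we write $\bar p=(p,1)$. A configuration is in \emph{general position} if any $d+1$ of its points are affinely independent. Its \emph{order type} assigns to each ordered $(d+1)$-subset its orientation. An \emph{abstract order type} is any alternating map $\chi$ from the ordered $(d+1)$-subsets of $[n]$ to $\{+,-\}$, where $n\ge d+2$. A \emph{Radon partition} $X\mid Y$ of $d+2$ points in general position is the partition by the signs of their affine dependency.

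We use three standard facts about labeled configurations in general position.
\begin{enumerate}
\item[(F1)] The order type determines which pairs of subsets have disjoint convex hulls.
\item[(F2)] If every partition of $A$ that is induced by a hyperplane is also induced by a hyperplane in $A'$, then $A$ and $A'$ have the same order type up to a global sign. Indeed, the number of these partitions depends only on $|A|$ and $d$, and they are the topes of the oriented matroid, which they determine \cite{OM}.
\item[(F3)] There are at most $n^{O(n)}$ order types of $n$ points in $\RR^d$ \cite{GP}.
\end{enumerate}

\subsection{Realization spaces}
A \emph{realization} of a complex $K$ is a placement of its vertices in $\RR^d$ in which disjoint faces have disjoint convex hulls. This is the same as a linear embedding: if two points of $|K|$ have the same image, cancel the common part of their barycentric coordinates. Realizations form an open set, and $\cR_d(K)$ is its quotient by the affine group. Likewise, $\cR(\chi)$ is the set of configurations of order type $\pm\chi$ modulo the affine group. We identify it with the set of configurations of order type $\chi$ whose first $d+1$ points are in a fixed position.

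A \emph{retraction} is a continuous map with a continuous section, and its target is a \emph{retract} of its source. Our sections will involve parameters that have to be sufficiently small, locally uniformly in a given configuration. A partition of unity then allows us to choose them as continuous functions of the configuration, and we do so without further comment.

Fix a simplex $\Delta=\conv(z_0,\dots,z_d)$ with barycenter $0$ and barycentric coordinates $\xi_0,\dots,\xi_d$. The following is a version of lexicographic extension \cite[Section~7.2]{OM}.

\begin{lem}\label{lem:lex}
Let $C$ be a finite set of interior points of $\Delta$ such that $C\cup\{z_0,\dots,z_d\}$ is in general position. Let $P$ be in general position and let $p_0,\dots,p_d\in P$ be distinct. For each $x\in C$, add to $P$ the point with homogeneous coordinates $\sum_l\eps^l\xi_l(x)\bar p_l$.

For small $\eps>0$, locally uniformly in $P$, the result is in general position, and its order type can be computed from those of $P$ and $C\cup\{z_0,\dots,z_d\}$. A $(d+1)$-tuple with exactly one new point keeps its orientation when this point is replaced by the first $p_l$ that is not in the tuple.
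\end{lem}

\begin{proof}
Expand a determinant with $j$ new points. The terms are indexed by the $j$-subsets $I\subseteq\{0,\dots,d\}$. Each is the product of $\eps^{\sum_{l\in I}l}$, a nonzero minor of the matrix $(\xi_l(x))$, and a determinant of $P$. The last factor is nonzero exactly when no $p_l$ with $l\in I$ is in the tuple. At least $j$ indices are available, and the $j$ smallest of them give the unique leading term.
\end{proof}

\subsection{Mn\"ev's universality theorem}
An \emph{open primary basic semi-algebraic set} is the solution set of finitely many strict polynomial inequalities with integer coefficients. The class $\ER$ consists of the problems that reduce in polynomial time to the existential theory of the reals.

\begin{thm}[\cite{Mne,Sho}]\label{thm:mnev}
In every fixed dimension $d\ge2$, each open primary basic semi-algebraic set is homotopy equivalent to $\cR(\chi)$ for some abstract order type $\chi$, and deciding whether $\cR(\chi)\neq\emptyset$ is $\ER$-complete.
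\end{thm}

The cited papers treat $d=2$. Lexicographic liftings raise the dimension and preserve both realizability and the homotopy type; see \cite[Sections~2.2 and~4.2]{APT} and \cite[Section~8.2]{OM}.

\section{Universality for simplicial complexes}\label{sec:complex}

This section proves the following.

\begin{thm}\label{thm:complex}
Fix $d\ge3$. From an abstract order type $\chi$ in dimension $d$ one can compute in polynomial time a connected sparse complex $K$ of dimension $\lceil d/2\rceil$ such that $\cR(\chi)$ is a retract of $\cR_d(K)$. In particular, $K$ is realizable in $\RR^d$ if and only if $\chi$ is realizable.
\end{thm}

The main step is Lemma~\ref{lem:gadget}, which gives a sparse complex that forces two vertices to lie on the same side of a hyperplane. The next three subsections prepare its ingredients.

\subsection{Detecting a separating hyperplane}
The affine dependencies of $d+3$ points in general position form a plane. When a vector makes a half-turn in this plane, its entries change sign one at a time, and at each change the other entries give a Radon partition. The number of positive entries moves in unit steps from some $m$ to $d+3-m$, and we may start with $m\neq(d+3)/2$. So it crosses the value $(d+3)/2$, in one step if $d$ is even and in two consecutive steps if $d$ is odd. We call the Radon partitions of such a crossing a \emph{passage}. Explicitly, a passage is
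\begin{itemize}
\item for even $d$, a Radon partition into two sets of size $k+1$;
\item for odd $d$, a pair of Radon partitions $X\setminus x\mid Y$ and $X\mid Y\setminus y$ with $|X|=|Y|=k+1$.
\end{itemize}
Thus every set of $d+3$ points in general position has a passage.

Let $\gamma(s)=(s,s^2,\dots,s^{d-1})$, and consider the points
\[
q_l=(\gamma(l),0)\quad(0\le l\le d),\qquad q_+=(\gamma(d+1),1),\qquad q_-=(\gamma(d+2),-d-2).
\]
Let $E$ and $O$ be the sets of points $q_l$, $1\le l\le d$, with $l$ even and odd, respectively. Then $|E|=d-k$ and $|O|=k$. Put $Q_a=\{a\}\cup E\cup O\cup\{q_+,q_-\}$.

\begin{lem}\label{lem:passage}
There is a neighborhood $U$ of $q_0=0$ with the following property. If the last coordinate of $a\in U$ has sign $\sigma\in\{+,-\}$, then $Q_a$ is in general position, its order type depends only on $\sigma$, and it has exactly one passage. This passage consists of $E\cup a\mid O\cup q_\sigma$ and, if $d$ is odd, of $E\cup a\cup q_{-\sigma}\mid O$.
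\end{lem}

\begin{proof}
Give $q_+$ and $q_-$ the indices $d+1$ and $d+2$. Finite differences of order $d+2$ annihilate polynomials of degree at most $d+1$. So the dependencies of $Q_{q_0}$ are spanned by
\[
\lambda_l=(-1)^l\tbinom{d+2}{l}(d+1-l)(d+2-l),\qquad
\mu_l=(-1)^{l+d+1}\tbinom{d+2}{l}(2d+3-2l).
\]
At $q_+$ and $q_-$ we have $\lambda=0$ and $\mu>0$. For $l\le d$ the quotient
\[
\frac{\mu_l}{\lambda_l}=(-1)^{d+1}\Big(\frac1{d+1-l}+\frac1{d+2-l}\Big)
\]
is strictly monotone in $l$. Hence the only dependencies with two zero entries are the multiples of $\lambda$. Equivalently, $\{q_0,\dots,q_d\}$ is the only dependent $(d+1)$-subset. This gives the first two claims.

Follow $\lambda\cos\theta+\mu\sin\theta$ through a half-turn, starting just below $\theta=0$. At first the $d-k+1$ entries of $E\cup q_0$ are positive. Then $q_+$ and $q_-$ become positive. The other entries then change sign in the order $d,\dots,0$ if $d$ is even, and $0,\dots,d$ if $d$ is odd. In both cases an even index comes first. So the count now alternates between $d-k+3$ and $d-k+2$, and it stays at least $(d+3)/2$.

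Replacing $q_0$ by $a$ splits the double step at $\theta=0$ in two, and the only crossing occurs there. These two Radon partitions come from perturbations of $\lambda$ that omit one of $q_\pm$. The last coordinate determines the sign of the other one, as stated.
\end{proof}

Choose two more points $r_\pm=(\gamma(s_\pm),\pm s_\pm)\in U$, where $s_+\neq s_-$ are sufficiently small positive rationals, and let
\[
Q=E\cup O\cup\{q_+,q_-,r_+,r_-\}.
\]
Any $k+1$ points of $Q$ are affinely independent, because they project to distinct points of $\gamma$.

Let $A=A^+\sqcup A^-$ be a finite set of further labels. In the \emph{model position}, $Q$ is placed as above, and each $a\in A^\sigma$ lies in $U$ with last coordinate of sign $\sigma$. A \emph{test} is a pair of nonempty sets of size at most $k+1$, both contained in $Q$ or both contained in one $Q_a$ with $a\in A$, whose convex hulls are disjoint in the model position. Another placement \emph{passes} the test if the two hulls are disjoint there too.

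\begin{lem}\label{lem:detect}
If a placement of $A\cup Q$ in general position passes all tests, then the hyperplane $H=\aff(E\cup O)$ separates $A^+$ from $A^-$.
\end{lem}

\begin{proof}
Let $a\in A^\sigma\cup\{r_\sigma\}$. The placement of $Q_a$ has a passage. Since the tests are passed, its Radon partitions also occur in the model position, so it is the passage of Lemma~\ref{lem:passage}. The partition $E\cup a\mid O\cup q_\sigma$ shows that $a$ and $q_\sigma$ lie on the same side of $H$. It remains to prove that $H$ separates $q_+$ from $q_-$. For odd $d$ this follows from the second partition of the passage.

Let $d=2k$. Consider the $k$-cycles $Z$ and $Z'$ that bound the simplices $E\cup\{r_+,r_-\}$ and $O\cup\{q_+,q_-\}$. In the model position, the facet $E\cup r_\sigma$ of $Z$ meets only the facet $O\cup q_\sigma$ of $Z'$, by Lemma~\ref{lem:passage}. Every other facet of $Z$ is close to $\conv((E\cup q_0)\setminus q_l)$ for some $q_l\in E$. This set misses $Z'$, since no nonzero dependency of $Q_{q_0}$ vanishes at $q_l$ and at a second point.

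Therefore, in the given placement too, exactly these two pairs of facets cross. The intersection number of $Z$ and $Z'$ is zero. The two facets of $Z$ have opposite coefficients, and so do those of $Z'$. Hence the two crossings have opposite signs. To compute the sign of a crossing, replace both $r_\sigma$ and $q_\sigma$ by the crossing point, which changes the orientation of neither facet. Up to a factor independent of $\sigma$, the sign is then the side of $H$ on which the crossing point lies. This is the side of $q_\sigma$.
\end{proof}

\subsection{Many polygons on few vertices}
The first two coordinates of a point $q\in Q\cup q_0$ have the form $(s_q,s_q^2)$. The numbers $s_q$ are distinct rationals, and they are positive except at $q_0$. For an integer $T$, let $B=[T]\times[T^2]$. We regard $\RR^3$ as the span of $e_1,e_2,e_3$ in $\RR^d$. For $w\in B$ and $t\in[T]$, put $v_t=(1,t,t^2)$, $v_t'=(0,1,2t)$ and
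\[
\psi_{w,t}(y)=(0,w)+y_1(v_t+2\eps w_1e_3)+\eps y_2v'_t+\delta\,(0,0,y_3,\dots,y_d).
\]
For $\eps,\delta>0$ this is an invertible affine map of $\RR^d$.

\begin{lem}\label{lem:polygons}
\begin{enumerate}
\item[(a)] For $q\in Q$, the point $\psi_{w,t}(q)$ depends only on $q$ and on $(0,w)+s_qv_t$. The latter takes $O(T^3)$ values.
\item[(b)] For $\delta=0$ and small $\eps>0$, each of the $T^4$ sets $\psi_{w,t}(Q\cup q_0)$ is the vertex set of a convex polygon. Two of these polygons are disjoint or meet only in a common vertex, which has the same $q$ and the same $(0,w)+s_qv_t$ in both.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F(x)=x+\eps(0,x_1^2,2x_1x_2)$, a bijection of $\RR^3$. For $\delta=0$ we have $\psi_{w,t}(q)=F((0,w)+s_qv_t)$, and the term with $\delta$ depends only on $q$. The points $(0,w)+s_qv_t$ have bounded denominators and lie in a box of size $O(1)\times O(T)\times O(T^2)$. This proves (a).

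The map $F$ sends each line $(0,w)+\RR v_t$ to a parabola. Disjoint lines give disjoint polygons for small $\eps$. Suppose that two of the lines meet at $p$, and let $t\ne u$ be their parameters. We have
\[
F(p+sv_t)=F(p)+s\,DF(p)v_t+\eps s^2v'_t,
\]
and likewise for $u$. Moreover,
\[
\det(v_t,v_u,v'_t)=-(u-t)^2,\qquad \det(v_t,v_u,v'_u)=(u-t)^2.
\]
So for small $\eps$ the plane spanned by the two tangents at $F(p)$ has the parabolas strictly on opposite sides, except for the point $F(p)$. This point belongs to an inscribed polygon only if it is a vertex, and its first coordinate determines $q$.
\end{proof}

\subsection{Confining distant points}
Next we show how a configuration with known order type can control other points. Put $z_{d+1}=z_d$.

\begin{lem}\label{lem:local}
There are a configuration $A\subset\RR^d$ in general position, pairwise disjoint subsets $X_j,Y_j\subset A$ with $|X_j|=k$ and $|Y_j|=d-k+1$, and indices $l(j)\in\{0,\dots,d+1\}$, with the following properties.
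\begin{enumerate}
\item[(a)] Let $A'$ have the order type of $A$ up to sign, and let $z'_0,\dots,z'_{d+1}$ be points such that $\conv(X'_j\cup z'_{l(j)})\cap\conv Y'_j=\emptyset$ for all $j$. Then $z'_0,\dots,z'_{d-1}$ span a hyperplane that has $z'_d$ and $z'_{d+1}$ strictly on the same side.
\item[(b)] The \emph{obstacles} $\conv Y_j$ and $\conv X_j+\RR_{\ge0}z_{l(j)}$ are pairwise disjoint and contain no points of $A$ other than their own vertices. The vector $z_{l(j)}$ is not parallel to $\aff X_j$. The function $\xi_0-\xi_1$ maps the sets $\conv X_j$ to disjoint intervals.
\item[(c)] Call a vector $u$ \emph{free} if all rays $a+\RR_{>0}u$, $a\in A$, miss all obstacles. Every linear hyperplane contains a nonzero vector near which almost all vectors are free.
\end{enumerate}
\end{lem}

\begin{proof}
Start with the points $b_i=z_i$, $0\le i\le d$. In the basis $\bar b_0,\dots,\bar b_d$, the vector $(z_l,0)$ lies in the open orthant $\Omega_l$ whose only positive coordinate has index $\min(l,d)$. Let $j$ run over all pairs of an index $l(j)$ and a closed orthant $C_j$ other than the closure of $\Omega_{l(j)}$. Choose a generic affine function $f_j$ whose homogenization is positive on the generators $\pm\bar b_i$ of $C_j$ and negative on $(z_{l(j)},0)$.

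In the hyperplane $\Pi_j=\{f_j=0\}$ choose a generic point $m_j$, and then a small generic $(d-k)$-simplex $Y_j$ with $m_j$ in its relative interior. Next choose a much smaller $(k-1)$-simplex $X_j\subset\Pi_j$ that crosses $Y_j$ transversally at $m_j$, a relative interior point of both. Finally, translate $Y_j$ by $\eta\nu_j$, where $f_j$ increases along $\nu_j$ and $\eta>0$ is smaller still. Let $A$ consist of the $b_i$ and the vertices of all these simplices, perturbed slightly into general position. The arguments below are stable under this perturbation.

(a) The vector $\eta(\nu_j,0)$ is a combination of $\bar Y_j\cup-\bar X_j$ with positive coefficients independent of $\eta$. A vector on which $f_j$ is positive is a positive multiple of $(\nu_j,0)$ plus a vector in the span of the untranslated $\bar Y_j\cup\bar X_j$. As $\eta\to0$, all its coefficients with respect to $\bar Y_j\cup-\bar X_j$ therefore tend to $+\infty$. So the cone spanned by $\bar Y_j\cup-\bar X_j$ contains the generators of $C_j$ in its interior. This is a property of the order type up to sign, and so it holds for $A'$.

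If $\bar z'_{l(j)}$ were in that cone, then $\conv(X'_j\cup z'_{l(j)})$ would meet $\conv Y'_j$. Hence each $\bar z'_l$ lies in the orthant $\Omega_l$ of the basis $\bar b'_0,\dots,\bar b'_d$. The barycentric coordinates of $z'_0,\dots,z'_d$ thus form a matrix with negative off-diagonal entries and column sums $1$. It is strictly diagonally dominant with positive diagonal, so its determinant is positive. The same holds with $z'_{d+1}$ in place of $z'_d$.

(b) Let $a\neq m_j$ be one of the points $b_i$, $m_i$, or a vertex of some $Y_i$. By genericity,
\begin{equation}\label{eq:generic}
m_j-a\ \text{ is not in the span of any two of }z_0,\dots,z_d .
\end{equation}
So the rays $m_j+\RR_{\ge0}z_{l(j)}$ have positive distance from each other and from the $b_i$. The values of $\xi_0-\xi_1$ at the points $m_j$ are distinct. The two obstacles with index $j$ are separated by a level set of $f_j$, and $z_{l(j)}$ is transversal to $\Pi_j$. As the simplices are small, (b) follows.

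(c) The directions from a point $a\in A$ to $\conv Y_j$ lie in a proper subspace. So do the directions from a point $a\in X_j$ to its own obstacle. All other directions that are not free lie, as the $X_j$ shrink, in an arbitrarily small neighborhood of a fixed finite union $Z$ of closed spherical arcs, namely those from $m_j-a$ to $z_{l(j)}$.

By \eqref{eq:generic} these arcs are shorter than $\pi$, and those on a common great circle all end at the same $z_l$. So they miss $-z_l$, and $Z$ contains no great circle. By compactness, neither does a small closed neighborhood of $Z$. Since every linear hyperplane contains a great circle of directions, (c) follows.
\end{proof}

\subsection{The construction}
The following gadget is the technical core of the paper.

\begin{lem}\label{lem:gadget}
There is a connected sparse $k$-dimensional complex $G$ with $d+2$ \emph{terminal} vertices $\zeta_0,\dots,\zeta_{d+1}$, no two in a common face, such that:
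\begin{enumerate}
\item[(i)] In every realization of $G$, the points $\zeta_0,\dots,\zeta_{d-1}$ span a hyperplane that has $\zeta_d$ and $\zeta_{d+1}$ strictly on the same side.
\item[(ii)] There is a placement with $\zeta_l$ at $z_l$, and with the other vertices in the interior of $\Delta$ and in general position together with $z_0,\dots,z_d$, that has the following property. Two disjoint faces either have disjoint convex hulls, or have the form $X\cup\zeta_d$ and $X'\cup\zeta_{d+1}$, where a hyperplane $\xi_0=\kappa\xi_1$ strictly separates the (possibly empty) sets $X$ and $X'$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{The complex.} Take $A$ from Lemma~\ref{lem:local}. Let $\Phi$ be the set of partitions $(A^+,A^-)$ of $A$ into two nonempty parts that are induced by a hyperplane. Let $T$ be large and put $W=B^\Phi$. For each $w\in W$ take a copy $A_w$ of $A$, and make the copies of $Y_j$ and of $X_j\cup\zeta_{l(j)}$ faces of $G$.

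A \emph{needle} is a triple $(\phi,w,t)\in\Phi\times W\times[T]$. Each needle receives a copy of $Q$. We identify the copies of $q\in Q$ in $(\phi,w,t)$ and $(\phi,w',t')$ when $w$ and $w'$ agree outside the component $\phi$ and
\[
(0,w_\phi)+s_qv_t=(0,w'_\phi)+s_qv_{t'} .
\]
The tests of the needle $(\phi,w,t)$ are those of its copy of $Q$ together with $A_w$, partitioned by $\phi$. Their number is at most a constant $M$, independent of $T$. For each needle choose one test uniformly and independently at random, and make its two sets faces of $G$.

A test uses at most one vertex of $A_w$, and two distinct lines meet at most once. So the tests of different needles share at most one vertex, and $G$ is sparse. By Lemma~\ref{lem:polygons}(a), $G$ has $O(|W|)$ vertices, where $|W|=T^{3|\Phi|}$.

\smallskip
\emph{Proof of (i).} Call an order type of the vertex set \emph{bad} if no $A_w$ has the order type of $A$ up to sign. Fix a bad order type. By (F2), for each $w$ some partition $\phi$ of $A_w$ is not induced by a hyperplane. By Lemma~\ref{lem:detect} and (F1), each of the $T$ needles $(\phi,w,t)$ then has a test that fails. So this order type realizes $G$ with probability at most
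\[
(1-1/M)^{T|W|}\le\exp(-T|W|/M).
\]
By (F3) there are only $\exp(O(|W|\log T))$ order types. We may therefore fix $T$ and the choice of tests so that no bad order type realizes $G$.

Lemma~\ref{lem:local}(a) now gives (i) for realizations in general position. If (i) failed for some other realization, a hyperplane through $\zeta_0,\dots,\zeta_{d-1}$ would weakly separate $\zeta_d$ from $\zeta_{d+1}$. After a small perturbation these $d$ points would span it and the separation would be strict. A further perturbation into general position gives a contradiction.

\smallskip
\emph{The placement.} For each $\phi$ choose a hyperplane that induces it and a point $c_\phi$ on this hyperplane. Choose a vector $u_\phi$ parallel to it as in Lemma~\ref{lem:local}(c). Take a linear isomorphism that sends $e_1$ to $u_\phi$, sends $\{y_d=0\}$ to the direction space of the hyperplane, and sends $e_d$ towards $A^+$. Let $L_\phi$ be this isomorphism preceded by $\operatorname{diag}(1,\theta,\theta^2,\dots,\theta^2)$. For small $\theta>0$, all vectors $L_\phi v_t$ are close to $u_\phi$, and for all $t$:
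\begin{enumerate}
\item[(P1)] The hyperplane $c_\phi+L_\phi\lin(v_t,v'_t,e_3,\dots,e_{d-1})$ induces $\phi$, and $L_\phi e_d$ points to the side of $A^+$.
\end{enumerate}
Perturb the maps $L_\phi$ generically. Put $o_w=o+\sum_\phi L_\phi(0,w_\phi)$ for a point $o$ to be chosen, and call $o_w+\RR L_\phi v_t$ the \emph{axis} of the needle $(\phi,w,t)$. Since $d\geq3$, and since $v_t$ is linearly independent of every nonzero vector with first coordinate zero, we obtain:
\begin{enumerate}
\item[(P2)] The vectors $L_\phi v_t$ are free, and are parallel neither to each other nor to any $z_l$. Rays in these directions from distinct points of $A$ are disjoint.
\item[(P3)] Two axes are disjoint, unless their needles have the same $w$, or have the same $\phi$ and the same components of $w$ outside $\phi$.
\end{enumerate}
Scale all $L_\phi$ by a common small factor and take $o$ generic and close to $0$. Then:
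\begin{enumerate}
\item[(P4)] The segments $[o_w,z_l]$, $0\le l\le d$, meet each other only in common endpoints. Such a segment meets only the axes with the same $w$, and only in $o_w$. The values of $\xi_0/\xi_1$ at the points $o_w$ are distinct.
\end{enumerate}
Finally choose $\eps$, then $\delta$, then $\rho$, positive and sufficiently small. Place $A_w$ at $o_w+\rho A$, and place the vertex $q$ of the needle $(\phi,w,t)$ at
\begin{equation}\label{eq:place}
o_w+\rho c_\phi+L_\phi\big(\psi_{w_\phi,t}(q)-(0,w_\phi)\big).
\end{equation}
This respects the identifications, by Lemma~\ref{lem:polygons}(a).

\smallskip
\emph{Proof of (ii).} For $\delta=\rho=0$, each needle spans a thin polygon along its axis, with $o_w$ as a vertex. Every face lies in such a polygon or in a segment $[o_w,z_l]$. The polygons and segments with the same $w$ lie in narrow cones around distinct rays from $o_w$. Together with (P3), (P4) and Lemma~\ref{lem:polygons}(b), this shows that any two polygons or segments meet at most in a common vertex. So two disjoint faces have disjoint hulls for $\delta=\rho=0$, and hence for small $\delta$ and $\rho$, except possibly in three cases.

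\emph{Case 1: both faces lie in the union of the two sets of one chosen test.} Formula \eqref{eq:place} is an invertible affine map of $q$. By (P1), for small $\rho$ the preimage of $A_w$ is in the model position. The hulls are disjoint by the definition of a test and the affine independence of its two sets.

\emph{Case 2: one face contains $\zeta_d$ and the other contains $\zeta_{d+1}$.} Their remaining vertices lie in a copy of some $X_j$ in $A_w$ and a copy of some $X_{j'}$ in $A_{w'}$, with $j\neq j'$. If $w\neq w'$, then $\xi_0/\xi_1$ separates them by (P4). If $w=w'$, it separates them by Lemma~\ref{lem:local}(b), because its differential at $o_w$ is close to a positive multiple of that of $\xi_0-\xi_1$.

\emph{Case 3: both faces have vertices in the same $A_w$, and neither previous case applies.} Translate by $-o_w$ and scale by $1/\rho$. Each face is then contained in a set $\conv S+\Gamma$. Here $S$ is the set of its vertices in $A$, and $\Gamma$ is either $\{0\}$ or a cone around $z_l$ or $L_\phi v_t$, as narrow as we wish. If both faces have a cone, the two directions are different. With rays in place of the cones, the two sets are disjoint by Lemma~\ref{lem:local}(b) and (P2). Since the directions are different, they remain disjoint for narrow cones.

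It remains to make $G$ connected. With $\zeta_d$ and $\zeta_{d+1}$ identified, $G$ is now embedded in $\Delta$. It does not separate the interior of $\Delta$: for $d\ge4$ it has codimension at least two, and for $d=3$ a path that meets a triangle can be led around one of its edges. So we can join the components by polygonal paths between non-terminal vertices. This preserves sparseness, (i) and the property in (ii). A last small perturbation gives general position.
\end{proof}

The gadget depends only on $d$. Although it was found at random, it is one fixed finite object, so an algorithm that uses it needs no randomness.

\subsection{Encoding an order type}

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
Call two $(d+1)$-subsets $F\cup i$ and $F\cup j$ of $[n]$ \emph{adjacent} if $\chi(F,i)=\chi(F,j)$.

If $\chi$ is realizable, this graph is connected. To see this, label a realization so that $1,\dots,d$ span a facet of its convex hull. Suppose that a subset $S$ contains $1,\dots,j-1$ but not $j$, where $j\le d+1$. Some affine function vanishes at $1,\dots,j-1$ and is positive at all other points. So $j$ has a positive barycentric coordinate at some $i\in S\setminus[j-1]$, and exchanging $i$ for $j$ leads to an adjacent subset. Repeating this, we reach $[d+1]$.

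If the graph is connected, form $K$ from the vertex set $[n]$ by attaching a copy of $G$ for each adjacent pair, with $\zeta_0,\dots,\zeta_{d-1}$ at $F$, with $\zeta_d$ at $i$, and with $\zeta_{d+1}$ at $j$. By Lemma~\ref{lem:gadget}(i), every realization of $K$ restricts to a configuration of order type $\pm\chi$ on $[n]$. This defines a continuous map $\cR_d(K)\to\cR(\chi)$.

If the graph is disconnected, then $\cR(\chi)=\emptyset$, and we attach a copy of $G$ for all $F,i,j$. Among any $d+2$ points in general position, two lie in the same part of the Radon partition, and hence on opposite sides of the hyperplane through the others. So $\cR_d(K)=\emptyset$. In both cases $K$ is connected and sparse, and has size $O(n^{d+2})$.

We now construct a section. Given a configuration in $\cR(\chi)$, insert the copies of $G$ one at a time. If the terminals of a copy are $p_0,\dots,p_{d+1}$, add its other vertices by Lemma~\ref{lem:lex}, using the placement of Lemma~\ref{lem:gadget}(ii) as $C$. The result depends continuously on the configuration. We check that it realizes $K$.

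Consider first one copy, and use the basis $\eps^l\bar p_l$, $0\le l\le d$, of $\RR^{d+1}$. Up to positive scalars, all its vertices except $p_{d+1}$ have the same coordinates $\xi_l$ as in Lemma~\ref{lem:gadget}(ii). Write $\bar p_{d+1}=\sum_l\alpha_l\bar p_l$, where all $\alpha_l\neq0$ and $\alpha_d>0$. After rescaling, its coordinates are $(\alpha_l\eps^{d-l}/\alpha_d)_l$, and they tend to those of $z_d$. So pairs of faces with disjoint hulls keep them. For the other pairs $X\cup\zeta_d$ and $X'\cup\zeta_{d+1}$, take the linear function
\[
\xi_0-\kappa\xi_1-\frac{\alpha_0\eps^{d-1}-\kappa\alpha_1\eps^{d-2}}{\alpha_{d-1}}\,\xi_{d-1}.
\]
It vanishes at the two distinct points $p_d$ and $p_{d+1}$, and for small $\eps$ it strictly separates $X$ from $X'$. So these faces have disjoint hulls too.

Now divide the vertices of $K$ into classes: each element of $[n]$ is a class, and so is the set of non-terminal vertices of each copy of $G$. By the last statement of Lemma~\ref{lem:lex} and induction, all transversals of $d+1$ given classes have the same orientation. By multilinearity, points taken from the convex hulls of at most $d+1$ distinct classes are affinely independent. Two disjoint faces that are not in a common copy of $G$ involve at most two classes each, and no class twice. Since $4\le d+1$, their hulls are disjoint.
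\end{proof}

By Lemma~\ref{lem:lex}, all realizations produced by this section are in general position and have the same order type. This order type can be computed from $\chi$ in polynomial time.

\section{Universality for triangulated surfaces}\label{sec:surface}

Let $d\in\{3,4\}$, so that the complex $K$ of Theorem~\ref{thm:complex} consists of edges and edge-disjoint triangles. Any surface that contains $K$ inherits its constraints. We have to find one that adds no constraints on the vertices $[n]$.

\subsection{Closing up a sparse complex}

\begin{lem}\label{lem:close}
Let $d\in\{3,4\}$, let $K$ be a connected sparse $2$-complex with at least seven vertices, and let $\omega$ be the order type of a realization of $K$ in general position. From $K$ and $\omega$ one can compute in polynomial time a surface $\Sigma\supset K$ such that every configuration of order type $\omega$ extends to a realization of $\Sigma$, continuously in the configuration. For $d=4$, the surface depends only on $K$.
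\end{lem}

\begin{proof}
Orient the triangles of $K$ arbitrarily. The link of each vertex $v$ is then a disjoint union of directed paths, some of which may be single points. We view it on the sphere of directions at $v$. First we make every link a single path, and then we double the resulting surface with boundary.

We use the following observation. Suppose that we add triangles containing $v$, whose new vertices are sufficiently close to $v$, and each of which has at most one other old vertex, a neighbor of $v$. \emph{If the new link of $v$ is embedded in the sphere of directions, then the new complex is embedded.} Indeed, the star of $v$ is embedded. As the new vertices tend to $v$, each new face tends to $v$ or to an old edge at $v$. So two disjoint faces that touch in the limit both lie in the star.

\smallskip
\emph{Joining the links for $d=4$.} Suppose that the link of $v$ has two paths, one ending in $x$ and the other starting in $x'$. Add a vertex $y$ by Lemma~\ref{lem:lex} with $p_0=v$, and add the oriented triangles $vxy$ and $vyx'$. By general position the link of $v$ is embedded, so the observation applies. Two paths in the link of $v$ are merged, one path in each of the links of $x$ and $x'$ is prolonged, and the link of $y$ is a path. After linearly many steps all links are single paths, and the vertices are still in general position.

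\smallskip
\emph{Joining the links for $d=3$.} Attach coherently oriented triangles to the edges of $K$ until each edge of $K$ lies in exactly two. The apex of each is a new vertex, added by Lemma~\ref{lem:lex} with $p_0p_1$ the edge. It is close to $p_0$, in a direction close to that of $p_1$, so the observation applies. The order type is still known. At each vertex $v$ of $K$, all paths of the link now start and end at apexes. We treat these vertices $v$ one at a time.

First connect the link of $v$ to a tree, using auxiliary non-crossing minor arcs between its vertices. This can be done greedily. Indeed, a shortest curve between vertices of different components that does not cross the current forest is a chain of great arcs between vertices. These arcs are shorter than $\pi$, since no two vertices are antipodal and a longer arc could be shortened. One of them joins different components. The crossings of arcs, and their cyclic order at each vertex, are determined by the order type.

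Next thicken the tree to a triangulated disc $D$. Put a new point on the bisector of each corner, close to its vertex; at a leaf use two points, at angles $\pm2\pi/3$ from its edge. This gives a thin quadrilateral on each side of each edge, which we cut by a diagonal, and a triangle at each leaf. The disc $D$ has a fixed combinatorial type and varies continuously with the configuration.

The rest takes place in a fixed subdivision of $D$ of polynomial size. Forget the auxiliary arcs. Join the last vertices of the link paths by a tree that otherwise avoids the paths, and walk around a thin neighborhood of the union, which is again a tree. The walk passes along each path once in each direction. Replace the part that runs in the direction of the path by the path itself, and delete a short piece elsewhere. We obtain one simple directed path that contains the whole link.

For each new vertex of this path, add a vertex close to $v$ in that direction, and cone the new arcs from $v$. The observation applies. The links of the other vertices of $K$ do not change, and the links of the apexes and of the new vertices are single paths.

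\smallskip
\emph{Doubling.} In both dimensions we now have a connected oriented surface with boundary $N\supset K$, all of whose vertices lie on the boundary. Take a second copy of $N$. Subdivide it with the midpoint $x_e$ of each interior edge $e$ and the barycenter $x_\tau$ of each triangle $\tau$. Gluing the two copies along the boundary gives a surface $\Sigma$.

We will displace the points $x_e$ and $x_\tau$ slightly. Before the displacement, a face of the second copy that has a vertex in $N$ touches only faces of $N$ with which it shares a vertex. So it suffices to ensure that $x_\tau$ leaves $\tau$ and that, for each interior edge $e=\tau\cap\tau'$, the segment $x_ex_\tau$ misses $\tau$ and $\tau'$.

For $d=3$, let $\nu_\tau$ be the positive unit normal of $\tau$. Move $x_\tau$ by $\eta\nu_\tau$ and $x_e$ by $\eta(\nu_\tau+\nu_{\tau'})$, with $\eta>0$ small. Since $\nu_{\tau'}\neq-\nu_\tau$, the segment lies strictly on the positive side of $\tau$. If the dihedral angle on the positive side is at least $\pi$, then $\tau'$ lies weakly on the negative side of $\tau$. Otherwise the segment also lies strictly on the positive side of $\tau'$. In both cases it misses both triangles.

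For $d=4$, choose a vertex $p_\tau\notin\tau$ of $N$ for each triangle, and a vertex $p_e\notin\tau\cup\tau'\cup\{p_\tau,p_{\tau'}\}$ for each interior edge. Move $x_\tau$ slightly towards $p_\tau$, and $x_e$ slightly towards $p_e$. By general position, both $\tau\cup\{x_e,x_\tau\}$ and $\tau'\cup\{x_e,x_\tau\}$ become affinely independent.
\end{proof}

\subsection{Topological universality}

\begin{thm}\label{thm:surface}
Let $d\in\{3,4\}$. From an abstract order type $\chi$ in dimension $d$ one can compute in polynomial time a surface $\Sigma$ such that $\cR(\chi)$ is a retract of $\cR_d(\Sigma)$.
\end{thm}

\begin{proof}
Compute $K$ by Theorem~\ref{thm:complex}. Compute the order type $\omega$ of its section from $\chi$ by the rule in Lemma~\ref{lem:lex}, and run the algorithm of Lemma~\ref{lem:close}. If $\chi$ is not realizable, the algorithm for $d=3$ may fail to return a surface containing $K$. In that case use the one for $d=4$, which is purely combinatorial.

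Since $\Sigma\supset K$, restriction gives a continuous map $\cR_d(\Sigma)\to\cR_d(K)\to\cR(\chi)$. If $\chi$ is not realizable, all three spaces are empty. Otherwise the section of Theorem~\ref{thm:complex}, followed by the extension of Lemma~\ref{lem:close}, is a section of this map.
\end{proof}

Combining this with Theorem~\ref{thm:mnev} gives the first statement below. Taking any non-realizable $\chi$ gives the second.

\begin{cor}\label{cor:univ}
Let $d\in\{3,4\}$. Every open primary basic semi-algebraic set is homotopy equivalent to a retract of $\cR_d(\Sigma)$ for some surface $\Sigma$.
\end{cor}

\begin{cor}\label{cor:four}
There is a surface that has no linear embedding in $\RR^4$.
\end{cor}

\subsection{Complexity}
Realizability of a complex belongs to $\ER$: guess the coordinates of the vertices, and a strictly separating hyperplane for each pair of disjoint faces. Theorems~\ref{thm:mnev} and~\ref{thm:surface} give the matching lower bound.

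\begin{cor}\label{cor:hard}
Deciding whether a surface has a linear embedding in $\RR^3$ is $\ER$-complete, and in particular NP-hard. The same holds in $\RR^4$.
\end{cor}

\begin{cor}\label{cor:gem}
For all $m$ and $d$ with $\max(3,m)\le d\le 2m$, deciding whether an $m$-dimensional complex has a linear embedding in $\RR^d$ is $\ER$-complete, even for sparse complexes.
\end{cor}

\begin{proof}
We have $\lceil d/2\rceil\le m\le d$. Add a disjoint $m$-simplex to the complex of Theorem~\ref{thm:complex}. This does not affect realizability, and Theorem~\ref{thm:mnev} applies.
\end{proof}

\end{document}
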